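# Soliton resolution and quantum friction for the Schrödinger–wave system

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Schrödinger–wave system is a translation-invariant Hamiltonian model of a quantum particle in a dissipative environment. Orbital stability results and numerical evidence of friction were known for it. We determine the long-time behaviour of every finite-energy solution, for every coupling strength and wave speed, without symmetry assumptions. On $\mathbb R^d$, $d\ge3$, every solution resolves in the energy norm into finitely many solitons at rest, a free Schrödinger wave and a free vibration of the environment. On $\mathbb T^d$, every solution converges to the set of stationary states.

## 1. Introduction

### 1.1 The model

Let $\mathbb X=\mathbb R^d$ or $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, and let $n\ge3$, $c>0$, $H_0=-\frac12\Delta_x$. For $(x,z)\in\mathbb X\times\mathbb R^n$ consider

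$$
i\partial_tu=H_0u+Vu,\qquad V=\sigma*\int\sigma_2\Psi\,dz,\qquad c^{-2}\partial_t^2\Psi-\Delta_z\Psi=-\sigma_2(z)\,\sigma*|u|^2. \tag{1.1}
$$

In the notation of Goudon and Rota Nodari [GR], $\sigma=\gamma\sigma_1$. We assume throughout:

* **(A1)** $\sigma\in C_c^\infty(\mathbb X)$ is real, even and not identically zero. If $\mathbb X=\mathbb T^d$, none of its Fourier coefficients vanishes.
* **(A2)** $\sigma_2\in C_c^\infty(\mathbb R^n)$ is real and radial, and $\hat\sigma_2$ has no zeros.

Condition (A2) is the Wiener condition of [BD, GR]. By (A1), convolution with $\sigma$ is injective on $L^1(\mathbb X)$; on $\mathbb R^d$ this holds because $\hat\sigma$ is analytic.

Put $\Gamma=(-\Delta_z)^{-1}\sigma_2$, $\kappa=\int\sigma_2\Gamma>0$, and

$$
\Psi_u=-\Gamma\,\sigma*|u|^2,\qquad V_u=-\kappa\,\sigma*\sigma*|u|^2,\qquad \mathcal H(u)=\tfrac12\|\nabla u\|_2^2-\tfrac\kappa2\|\sigma*|u|^2\|_2^2 .
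$$

Write $\vec\Psi=(\Psi,\partial_t\Psi)$, $\vec\Psi_u=(\Psi_u,0)$ and $\|\vec\Psi\|_{\mathcal F}^2=\iint|\nabla_z\Psi|^2+c^{-2}|\partial_t\Psi|^2$. Data in $H^1\times\mathcal F$ give a unique global solution [GR, Appendix C], called a *finite-energy solution*. It conserves

$$
M=\|u\|_2^2,\qquad \mathcal E=\mathcal H(u)+\tfrac12\|\vec\Psi-\vec\Psi_u\|_{\mathcal F}^2. \tag{1.2}
$$

It is bounded in $H^1\times\mathcal F$, because $\|\sigma*|u|^2\|_2\le\|\sigma\|_2M$. A *free wave* is a finite-energy solution of $\partial_t^2\Psi=c^2\Delta_z\Psi$.

A *stationary state* is a $Q\in H^1$ such that $(H_0+V_Q)Q=EQ$ for some $E\in\mathbb R$. It generates the soliton at rest $(e^{-iEt}Q,\Psi_Q)$.

Given a solution, let $\mathcal L$ be the set of its *limit profiles*: the weak $H^1$ limits of $u(t_\nu,\cdot+y_\nu)$ with $t_\nu\to\infty$ and $y_\nu\in\mathbb X$. By a diagonal argument, $\mathcal L$ is weakly compact.

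### 1.2 Previous results

Bruneau and De Bièvre [BD] introduced the classical version of (1.1). They proved that for $n=3$ and large $c$ the environment brings a single particle to rest. For several classical particles, the recent paper [GMOR] proves nonlinear relaxation for two symmetric particles on a line.

The central question about (1.1) is whether the environment also damps a quantum particle. Goudon and Vivion proved existence and orbital stability of ground states on $\mathbb R^d$ [GV1], and observed friction numerically [GV2]. On $\mathbb T^d$, under the condition $4\kappa\|\sigma\|_1^2<1$, [GR] proves that the constant plane wave is orbitally stable and that the other plane waves are unstable. None of these results gives convergence as $t\to\infty$, even near a ground state.

For non-integrable Schrödinger equations with large solitons and general data, the known decompositions do not identify the non-radiating part. Tao obtained an attractor in $\dot H^1$ for the radial cubic equation in $\mathbb R^3$ [T1], and an $H^1$ attractor, compact modulo translations of finitely many components, for $d\ge5$ [T2]. See [LS, J] for later developments. As observed in [T2], soliton resolution essentially amounts to showing that this attractor consists of solitons. Attraction to solitary waves is known for certain models with spatially localized nonlinearity, for example [KK].

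### 1.3 Results

**Theorem A (soliton resolution and friction).** *Let $\mathbb X=\mathbb R^d$, $d\ge3$. The infimum $M_*$ of the masses of nonzero stationary states is positive. For every finite-energy solution there are $u_+\in H^1$ and a free wave $\Psi_+$ with the following property. Every sequence $t_\nu\to\infty$ has a subsequence along which*

$$
u(t_\nu)=\sum_{j=1}^JQ_j(\cdot-x_{j,\nu})+e^{-it_\nu H_0}u_++r_\nu,\qquad \|\nabla r_\nu\|_2\to0, \tag{1.3}
$$

$$
\Big\|\vec\Psi(t_\nu)-\sum_{j=1}^J\vec\Psi_{Q_j(\cdot-x_{j,\nu})}-\vec\Psi_+(t_\nu)\Big\|_{\mathcal F}\to0. \tag{1.4}
$$

*Here $0\le J\le M/M_*$, the $Q_j$ are nonzero stationary states, and $|x_{i,\nu}-x_{j,\nu}|\to\infty$ for $i\ne j$. Moreover:*

1. *All solitons have zero asymptotic velocity: $x_{j,\nu}=o(t_\nu)$.*
2. *$\mathcal E=\sum_j\mathcal H(Q_j)+\frac12\|\nabla u_+\|_2^2+\frac12\|\vec\Psi_+\|_{\mathcal F}^2$.*
3. *If $d\ge5$, then $\|r_\nu\|_{H^1}\to0$. The same holds for $d=3,4$, unless for some $Q\in\mathcal L$ the equation $(H_0+V_Q)w=0$ has a nonzero solution vanishing at infinity.*

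Since the sequence is arbitrary, the $\dot H^1$ distance from $u(t)-e^{-itH_0}u_+$ to the sums of at most $M/M_*$ stationary states tends to zero as $t\to\infty$. Every solution with $M<M_*$ scatters in $H^1$, and this threshold is sharp. Every solution with $\mathcal E<0$ has $J\ge1$.

**Theorem B (relaxation on the torus).** *Let $\mathbb X=\mathbb T^d$, $d\ge1$, and let $s<1$.*

1. *For every finite-energy solution, the $H^s$ distance from $u(t)$ to the stationary states of mass $M$ tends to zero. Also $\|\vec\Psi(t)-\vec\Psi_{u(t)}-\vec\Psi_+(t)\|_{\mathcal F}\to0$ for some free wave $\Psi_+$.*
2. *If $4\kappa\|\sigma\|_1^2<1$, the constant plane wave is asymptotically stable. That is, for data close to $(1,\vec\Psi_1)$ in $H^1\times\mathcal F$ we have $\inf_\theta\|u(t)-e^{i\theta}\alpha_M\|_{H^s}\to0$, where $\alpha_M=(2\pi)^{-d/2}M^{1/2}$.*
3. *Let $Q\neq0$ be a stationary state that is not a constant multiple of a positive function, for example a nonconstant plane wave. Then, at any coupling strength, there are $\varepsilon_0>0$ and data arbitrarily close to $(Q,\vec\Psi_Q)$ such that*
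$$\liminf_{t\to\infty}\ \inf_{\theta,y}\|u(t)-e^{i\theta}Q(\cdot-y)\|_{H^1}\ge\varepsilon_0 .$$

The condition on the nonzero Fourier modes in (A1) is necessary for part 1. If $\hat\sigma(\ell)=0$ with $\ell\neq0$, then $e^{i\omega t}(1+e^{i\ell\cdot x-i|\ell|^2t/2})$ solves (1.1), for a suitable $\omega$, with a static field.

Both theorems rest on a linear rigidity result.

**Theorem C.** *Let $V$ be real, smooth and bounded with all its derivatives on $\mathbb X$, and let $H=H_0+V$. If $0\neq Q\in H^1$ and $|e^{-itH}Q|=|Q|$ a.e. for every $t\in\mathbb R$, then $Q$ is an eigenfunction of $H$.*

**What is not claimed.** As in [T2], the profiles in (1.3) may depend on the sequence. In the exceptional case of Theorem A(3), we do not exclude mass escaping at zero frequency, although it would carry no energy. On the torus we do not claim convergence in $H^1$. We give no rates.

**Method.** Bounded energy and the Wiener condition force the density to become static; this idea goes back to Komech, Spohn and Kunze [KSK]. Theorem C then identifies all limit profiles. To control the radiation on $\mathbb R^d$, we prove that $Vu$ is square integrable in time at all positive time frequencies. This needs no spectral information about the linearization at the solitons and no control of their trajectories.

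### 1.4 Quoted results

Besides the RAGE theorem and unique continuation from open sets, we use the following. In (T2) and (T3), $d\ge3$ and $p_d=2(d+1)/(d-1)$.

* **(T1)** [BZ] If $B$ is a ball, every $U\in H^1(B;\mathbb S^1)$ equals $e^{i\theta}$ for some $\theta\in H^1(B;\mathbb R)$, unique modulo $2\pi\mathbb Z$.
* **(T2)** [KRS] $\|(H_0-\zeta)^{-1}\|_{L^{p_d'}\to L^{p_d}}\le C|\zeta|^{-1/(d+1)}$ for $\zeta\in\mathbb C\setminus[0,\infty)$.
* **(T3)** If $V\in L^{(d+1)/2}(\mathbb R^d)$ is real and $E>0$, then $\sup_{0<\epsilon\le1}\|(H_0+V-E-i\epsilon)^{-1}\|_{L^{p_d'}\to L^{p_d}}<\infty$. This is [IS, Theorem 1.3] combined with the absence of positive eigenvalues [KT].
* **(T4)** A real-analytic function on a Hilbert space whose Hessian at a critical point is Fredholm takes the same value at all nearby critical points. This follows from the Łojasiewicz–Simon inequality [C].

## 2. Rigidity: proof of Theorem C

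Formally, the phase increment $\theta$ satisfies $\operatorname{div}(|Q|^2\nabla\theta)=0$, and one multiplies by $\theta$. This computation is familiar from density functional theory [RG]. The work lies in handling the zeros of $Q$ at $H^1$ regularity.

Let $w(t)=e^{-itH}Q$, $r=|Q|$ and $\mathbf j(t)=\operatorname{Im}(\bar w\nabla w)$. The map $w$ is continuous and bounded into $H^1$, and $C^1$ into $H^{-1}$.

**Step 1: the density is carried by an open set.** The orbit is bounded in $H^1$ and tight, hence precompact in $L^2$. By the RAGE theorem,
$$w(t)=\sum_je^{-iE_jt}\varphi_j,$$
where the $\varphi_j$ are nonzero eigenfunctions with distinct eigenvalues $E_j$, and $\sum\|\varphi_j\|_{H^1}^2<\infty$. The $\varphi_j$ are smooth, and on $\mathbb R^d$ they vanish at infinity. Averaging $|w(t)|^2$ in time gives
$$r^2=\sum_j|\varphi_j|^2\quad\text{a.e.}$$
So $r$ is locally bounded away from zero on the open set $O=\bigcup_j\{\varphi_j\ne0\}$, and $r=0$ a.e. outside $O$.

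Let $r_N=(\sum_{j\le N}|\varphi_j|^2)^{1/2}$ and $\zeta_N=(r_N-1/N)_+$. Then $\zeta_N$ is Lipschitz with compact support in $O$. Its gradient is $1_{r_N>1/N}\,r_N^{-1}\operatorname{Re}\sum_{j\le N}\bar\varphi_j\nabla\varphi_j$. This converges a.e. and is dominated by $(\sum|\nabla\varphi_j|^2)^{1/2}\in L^2$. Thus $\zeta_N\to r$ in $H^1$.

The functions $\eta_N=\zeta_N/r\in H^1$ therefore have compact support in $O$ and satisfy

$$
0\le\eta_N\le1,\qquad\eta_N\to1\text{ a.e. on }O,\qquad r\nabla\eta_N=\nabla\zeta_N-\eta_N\nabla r\to0\text{ in }L^2(O). \tag{2.1}
$$

**Step 2: a single-valued phase increment.** On a ball $B\Subset O$, the function $U(t)=w(t)\bar Q/r^2$ lies in $H^1(B;\mathbb S^1)$. By (T1), $U(t)=e^{i\theta(t)}$, and

$$
r^2\nabla\theta(t)=\mathbf j(t)-\mathbf j(0). \tag{2.2}
$$

Now $w/r$ is unimodular and continuous in $t$ in measure, and $1/r$ is bounded on $B$. Hence $\nabla\theta(t)$ is continuous in $L^2(B)$.

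Let $\theta_B(t)$ be the mean of $\theta(t)$ on $B$. By Poincaré's inequality, $\theta-\theta_B$ is continuous in $H^1(B)$. So $e^{i\theta_B}=Ue^{-i(\theta-\theta_B)}$ is a continuous path in $\mathbb S^1$. Lifting this path, we find a unique choice $\theta\in C(\mathbb R;H^1(B))$ with $\theta(0)=0$.

By uniqueness, these choices agree on overlapping balls. They define $\theta(t)\in H^1_{\rm loc}(O)$, and $r\nabla\theta(t)\in L^2(O)$ by (2.2).

**Step 3: the increment is locally constant.** Let $\psi\in H^1\cap L^\infty$ be real, with $r\nabla\psi\in L^2$. Then $\psi w(t)$ is bounded and weakly continuous in $H^1$. Since $|w(t+h)|=|w(t)|$,
$$\operatorname{Re}\big\langle h^{-1}(w(t+h)-w(t)),\ \psi\,(w(t+h)+w(t))\big\rangle=0 .$$
Letting $h\to0$ gives $\int\mathbf j(t)\cdot\nabla\psi=0$ for every $t$.

Fix $t$, write $\theta=\theta(t)$, and take $\psi=\eta_N\arctan\theta$. Subtracting the identities at times $t$ and $0$ gives
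$$\int_O\eta_N\frac{r^2|\nabla\theta|^2}{1+\theta^2}\le\frac\pi2\|r\nabla\theta\|_{L^2(O)}\|r\nabla\eta_N\|_{L^2(O)} .$$
By (2.1), $\nabla\theta=0$ on $O$.

On a fixed ball $B\Subset O$ we thus have $w(t)=e^{i\theta_B(t)}Q$. Averaging $e^{iE_jt}w(t)$ in time gives $\varphi_j=c_jQ$ on $B$. By unique continuation, $c_j\neq0$. Hence $HQ=E_jQ$ on $B$ for every $j$, so there is only one $j$. ∎

## 3. Radiation damping

In this section $\mathbb X$ and $d$ are arbitrary. Fix a finite-energy solution for $t\ge0$; constants may depend on it. **We extend $u$ by zero to $t<0$**, and put $f=\sigma*|u|^2$. For $t>0$, the derivative $\partial_tf=-\nabla\sigma*\operatorname{Im}(\bar u\nabla u)$ is bounded in $L^2$.

A *multiplier* is a function $\phi\in\mathbb C+C_c^\infty(\mathbb R)$. With $D=i\partial_t$, the operator $\phi(D)$ is convolution in time with a finite measure $\check\phi$, and $\phi(D)e^{-iEt}=\phi(E)e^{-iEt}$. Fix $\beta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $\beta_\lambda=\beta(\cdot/\lambda)$.

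Set $\Omega=c|\nabla_z|$, $g=|\nabla_z|^{-1}\sigma_2$, $b=|\nabla_z|\Psi+ic^{-1}\partial_t\Psi$ and $a=b+gf$. Then $\|a\|_2=\|\vec\Psi-\vec\Psi_u\|_{\mathcal F}$, and for $t>0$

$$
\partial_tb=-i\Omega(b+gf),\qquad\partial_ta=-i\Omega a+g\,\partial_tf . \tag{3.1}
$$

The spectral measure of $g$ for $\Omega$ is $\mu(\omega)\,d\omega$ on $(0,\infty)$, where
$$\mu(\omega)=C|\omega|^{n-3}\hat\sigma_2(\omega e_1/c)^2 .$$
Let $K(t)=\int_0^\infty\cos(\omega t)\mu(\omega)\,d\omega$. Then $K(0)=\kappa$ and $K(t)\to0$ as $t\to\infty$. Since $\omega\mu\in W^{2,1}(\mathbb R)$ and $\omega^2\mu\in W^{3,1}(\mathbb R)$,

$$
|K'(t)|\le C\langle t\rangle^{-2},\qquad|K''(t)|\le C\langle t\rangle^{-3}. \tag{3.2}
$$

As $K'(0)=0$, the kernel $P=-1_{t>0}K'$ lies in $W^{1,1}(\mathbb R)$, and $\int P=\kappa$. Solving (3.1) for $b$ gives

$$
V=V^0+W,\qquad V^0=\sigma*\operatorname{Re}\langle e^{-it\Omega}b(0),g\rangle_{L^2_z},\qquad W=-P*_t(\sigma*f). \tag{3.3}
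$$

We use (3.3) to define $V$ for all real $t$.

**Lemma 3.1.** *Let $N$ be any positive integer.*

1. *$V^0\in H^N(\mathbb R\times\mathbb X)$.*
2. *If $\phi\in C_c^\infty(\mathbb R\setminus\{0\})$, then*
$$\|\phi(D)f\|_{L^2(\mathbb R\times\mathbb X)}\le C\sup_\omega\frac{|\phi(\omega)|}{|\omega|\,\mu(\omega)^{1/2}} .$$
*Hence $\phi(D)W\in H^N(\mathbb R\times\mathbb X)$.*
3. *$\partial_t\beta_\delta(D)f\in L^n(\mathbb R;L^2)$ for every $\delta>0$.*
4. *As $t\to\infty$, $f(t+s)-f(t)\to0$ in $L^2$ for every $s$, and $V(t)-V_{u(t)}\to0$ in $H^N$.*

*Proof.* (1) In polar coordinates,
$$\langle e^{-it\Omega}b(0),g\rangle_{L^2_z}=\int_0^\infty e^{-it\omega}h(x,\omega)\,d\omega,$$
where $\iint|h|^2/\mu\le\|b(0)\|_2^2$ by Cauchy–Schwarz on spheres. Since $\langle\omega\rangle^{2N}\mu$ is bounded, Plancherel's theorem controls the time derivatives. Convolution with $\sigma$ controls the space derivatives.

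(2) By (3.1), uniformly in $T$,
$$\int_0^\infty\omega^2\mu(\omega)\Big\|\int_0^Te^{is\omega}f(s)\,ds\Big\|_2^2d\omega=\|e^{iT\Omega}b(T)-b(0)\|_2^2\le C .$$
The same bound holds for negative $\omega$, because $f$ is real. Apply Plancherel's theorem to $\phi(D)(1_{[0,T]}f)$, and use Fatou's lemma as $T\to\infty$.

(3) Decompose into the pieces $\partial_t(\beta_\lambda-\beta_{\lambda/2})(D)f$ with $\lambda=2^{-l}\delta$, $l\ge0$. Each piece is $O(\lambda)$ in $L^\infty_tL^2_x$. By (2), it is $O(\lambda^{-(n-3)/2})$ in $L^2_tL^2_x$. So it is $O(\lambda^{1/n})$ in $L^n_tL^2_x$, which is summable.

(4) Write
$$f=\beta_\delta(D)f+(\beta_\Lambda-\beta_\delta)(D)f+(1-\beta_\Lambda)(D)f .$$
The first term has time derivative $O(\delta)$ in $L^2$. The second lies in $H^1(\mathbb R;L^2)$ by (2), so it tends to zero. The third is $O(1/\Lambda)$ for $t\ge1$, because $f$ is bounded, and Lipschitz for $t>0$. Letting $\delta\to0$ and $\Lambda\to\infty$ proves the first claim. The second follows from (1), (3.3) and dominated convergence. ∎

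**Proposition 3.2.** *Suppose $t_\nu\to\infty$ and $u(t_\nu,\cdot+y_\nu)\rightharpoonup Q$. Then $Q$ is a stationary state, say with eigenvalue $E$. For each $s$,*
$$u(t_\nu+s,\cdot+y_\nu)\rightharpoonup e^{-isE}Q\quad\text{in }H^1,$$
*and both $V(t_\nu+s,\cdot+y_\nu)$ and $W(t_\nu+s,\cdot+y_\nu)$ converge locally uniformly to $V_Q$.*

*Proof.* On each compact interval of $s$, for large $\nu$, the translated solutions are bounded in $H^1$ and equi-Lipschitz in $H^{-1}$. Along a subsequence they converge for every $s$ to some $w(s)$, weakly in $H^1$ and strongly in $L^2_{\rm loc}$.

Since $\sigma$ has compact support, Lemma 3.1(4) gives $\sigma*|w(s)|^2=\sigma*|Q|^2$. Hence $|w(s)|=|Q|$. Parts (1) and (4) of the lemma give the convergence of the potentials. Passing to the limit in the equation yields $w(s)=e^{-is(H_0+V_Q)}Q$, and Theorem C applies unless $Q=0$, which is trivial. The limit does not depend on the subsequence, so the whole sequence converges. ∎

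**Proposition 3.3.** *There is a free wave $\Psi_+$ such that $\|\vec\Psi(t)-\vec\Psi_{u(t)}-\vec\Psi_+(t)\|_{\mathcal F}\to0$.*

*Proof.* We must show that the bounded function $A(t)=e^{it\Omega}a(t)$ converges in $L^2$. Its derivative is $e^{it\Omega}g\,\partial_tf$. The pairing of this derivative with $h(x)\varphi(z)$ is integrable in $t$ whenever $h\in L^2$ and $\hat\varphi\in C_c^\infty(\mathbb R^n\setminus\{0\})$. So $A(t)$ has a weak limit $a_+$.

Fix $t$ and put $F(s)=f(s)-f(t)$. Then
$$\operatorname{Re}\langle A(t)-A(0),A(T)-A(t)\rangle=\int_0^t\!\!\int_t^TK(s'-s)\langle F'(s),F'(s')\rangle\,ds'ds .$$
Integrate by parts in $s'$, let $T\to\infty$, and integrate by parts in $s$. Since $F(t)=0$,

$$
\begin{aligned}
\operatorname{Re}\langle A(t)-A(0),a_+-A(t)\rangle={}&\int_t^\infty K'(s')\langle F(0),F(s')\rangle\,ds'\\
&-\int_0^t\!\!\int_t^\infty K''(s'-s)\langle F(s),F(s')\rangle\,ds'ds .
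\end{aligned}
$$

As $t\to\infty$, the right side tends to zero by (3.2), Lemma 3.1(4) and dominated convergence in the variables $s-t$, $s'-t$. By weak convergence, the left side equals $-\|A(t)-a_+\|_2^2+o(1)$. ∎

## 4. The torus: proof of Theorem B

**Part 1** follows from Propositions 3.2 and 3.3 and the compactness of $H^1(\mathbb T^d)\subset H^s(\mathbb T^d)$.

**Part 2.** We first recover the orbital stability of [GR]. Up to a phase, write a function of mass $M$ as $\alpha+q$, with $0\le\alpha\le\alpha_M$ and $\int q=0$. Then
$$\mathcal H(\alpha+q)-\mathcal H(\alpha_M)\ge\tfrac12\|\nabla q\|_2^2-\tfrac\kappa2\big(2\alpha\|\sigma\|_1\|q\|_2+C\|q\|_2^2\big)^2 .$$
Recall that $\|q\|_2\le\|\nabla q\|_2$. If $\alpha_M$ is near $1$ and $\|q\|_2$ is small, the right side is at least a positive constant times $\|q\|_{H^1}^2$. Since $\mathcal H(u(t))\le\mathcal E$, continuity shows that $q(t)$ stays small in $H^1$.

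So every limit profile is, up to a phase, a stationary state $Q=\alpha+q$ with $q$ small. Integrating its equation gives $\|V_Q-E\|_\infty\le C\|q\|_2$. Testing the equation against $q$ gives
$$\tfrac12\|\nabla q\|_2^2=-\alpha\int V_Q\operatorname{Re}q-\int(V_Q-E)|q|^2\le2\kappa\alpha^2\|\sigma\|_1^2\|q\|_2^2+C\|q\|_2^3 .$$
Hence $q=0$.

**Part 3.** The lowest eigenvalue of $H=H_0+V_Q$ is simple and has a positive eigenfunction $\varphi$. So it lies strictly below the eigenvalue of $Q$. Normalize $\|\varphi\|_2=\|Q\|_2$, and put $u_\epsilon=Q\cos\epsilon+\varphi\sin\epsilon$ for small $\epsilon>0$. The interaction energy is concave in $|u|^2$, so
$$\mathcal H(u_\epsilon)-\mathcal H(Q)\le\langle Hu_\epsilon,u_\epsilon\rangle-\langle HQ,Q\rangle<0 .$$

Take the data $(u_\epsilon,\vec\Psi_{u_\epsilon})$. By (1.2), every limit profile $Q'$ is a stationary state with the same mass as $Q$ and $\mathcal H(Q')<\mathcal H(Q)$.

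Stationary states of this mass are the critical points of the analytic function $\mathcal H$ on the mass sphere in $H^1$. Its Hessian at $Q$ is the identity plus a compact operator. By (T4), $\|Q'-e^{i\theta}Q(\cdot-y)\|_{H^1}\ge\varepsilon_0$ for all $\theta,y$, with $\varepsilon_0$ depending only on $Q$. Weak lower semicontinuity of the norm finishes the proof. ∎

## 5. The solitons on $\mathbb R^d$

From now on $\mathbb X=\mathbb R^d$ with $d\ge3$. For $y\in\mathbb Z^d$ let $C_y=y+[0,1)^d$. Let $\ell^pL^q$ be the space with norm $\big\|\,\|h\|_{L^q(C_y)}\big\|_{\ell^p_y}$, and set
$$Y=\ell^8L^2,\qquad Y'=\ell^{8/7}L^2 .$$
For $2\le p\le8$ we have $L^p\subset Y$ and $Y'\subset L^{p'}$. Hölder's inequality gives $\|Zw\|_{Y'}\le\|Z\|_{\ell^{4/3}L^\infty}\|w\|_Y$. Unitarity and the dispersive estimate give

$$
\|e^{-itH_0}\|_{Y'\to Y}\le C\langle t\rangle^{-9/8}. \tag{5.1}
$$

By density, $e^{-itH_0}h\to0$ in $Y$ for every $h\in L^2$. Expanding the square in the first inequality below and dualizing, we also get

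$$
\Big\|\int e^{isH_0}F(s)\,ds\Big\|_2\le C\|F\|_{L^2_tY'},\qquad\|e^{-itH_0}h\|_{L^2_tY}\le C\|h\|_2 . \tag{5.2}
$$

For $\operatorname{Im}\zeta\ge0$ define
$$R(\zeta)=i\int_0^\infty e^{is(\zeta-H_0)}ds,\qquad GF(t)=i\int_0^\infty e^{-isH_0}F(t-s)\,ds .$$
The operators $R(\zeta):Y'\to Y$ are uniformly bounded and norm continuous in $\zeta$. They equal $(H_0-\zeta)^{-1}$ when $\operatorname{Im}\zeta>0$.

The potential $V(t)$ is bounded in every $H^N$, so $Vu$ is bounded in $Y'$. Testing Duhamel's formula against elements of $Y'$ and using (5.1), we see that the weak $H^1$ limit
$$u_+=\operatorname*{w-lim}_{t\to\infty}e^{itH_0}u(t)$$
exists.

### The mass gap

Let $Q\neq0$ be a stationary state with eigenvalue $E$. Duhamel's formula for $e^{-iEt}Q$, started at $-\infty$, gives $Q=-R(E)V_QQ$. Therefore
$$1\le C\|V_Q\|_{\ell^{4/3}L^\infty}\le C\|V_Q\|_{\ell^1L^\infty}^{3/4}\|V_Q\|_\infty^{1/4}.$$
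Also $\|V_Q\|_\infty\le\|V_Q\|_{\ell^1L^\infty}\le C\|Q\|_2^2$. Hence $M_*>0$, and there is $\eta>0$ such that

$$
\|V_Q\|_\infty>\eta\qquad\text{for all }Q\in\mathcal L\setminus\{0\}. \tag{5.3}
$$

### Extraction of the profiles

Let $t_\nu\to\infty$. Suppose we have found $J\ge0$ mutually diverging sequences $x_{j,\nu}$ with $u(t_\nu,\cdot+x_{j,\nu})\rightharpoonup Q_j\ne0$. The $Q_j$ are stationary by Proposition 3.2, and $JM_*\le\sum\|Q_j\|_2^2\le M$. Put
$$Q_{j,\nu}=Q_j(\cdot-x_{j,\nu}),\qquad w_\nu=u(t_\nu)-\sum_jQ_{j,\nu}.$$

If $w_\nu\not\to0$ in $\ell^\infty L^2$, Rellich's theorem gives translates of a subsequence with a nonzero weak limit. The new centres diverge from the old ones, so this limit is a further profile of $u(t_\nu)$. The process therefore stops with $J\le M/M_*$ and $w_\nu\to0$ in $\ell^\infty L^2$.

We have $\|\sigma*(w\bar h)\|_2\le C\|w\|_{\ell^\infty L^2}\|h\|_2$, and products of distinct $Q_{j,\nu}$ tend to zero in $L^1$. Thus

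$$
f(t_\nu)-\sum_j\sigma*|Q_{j,\nu}|^2\to0\quad\text{in }L^2. \tag{5.4}
$$

Together with Proposition 3.3, this proves (1.4).

Let $E_j$ be the eigenvalue of $Q_j$, and define
$$r_\nu(s)=u(t_\nu+s)-e^{-i(t_\nu+s)H_0}u_+-\sum_je^{-isE_j}Q_{j,\nu},$$
so that $r_\nu=r_\nu(0)$. For $s>-t_\nu$ we have $(i\partial_s-H_0)r_\nu(s)=F_\nu(s)$, where
$$F_\nu(s)=\Big(V(t_\nu+s)-\sum_jV_{Q_{j,\nu}}\Big)u(t_\nu+s)+\sum_jV_{Q_{j,\nu}}\big(u(t_\nu+s)-e^{-isE_j}Q_{j,\nu}\big).$$
By (5.4), Lemma 3.1(4), Proposition 3.2 and Rellich's theorem,

$$
\sup_{\nu,s}\|F_\nu(s)\|_{L^1\cap L^2}<\infty,\qquad\|F_\nu(s)\|_{L^1\cap L^2}\to0\ \text{ for each }s. \tag{5.5}
$$

### Friction: proof of Theorem A(1)

By (5.3), the weakly open sets $\{Q\in\mathcal L:\sup_{|x|\le L}|V_Q|>\eta\}$, $L>0$, cover the weakly compact set $\{Q\in\mathcal L:|V_Q(0)|\ge\eta\}$. They increase with $L$, so a single $L$ suffices.

Fix $T>0$. We claim that for all large $t$, if $|V(t+T,x)|\ge\eta$, then $|V(t,x')|\ge\eta$ for some $x'$ with $|x-x'|\le L$. Otherwise Proposition 3.2 would produce $Q\in\mathcal L$ with $|V_Q(0)|\ge\eta$ and $\sup_{|x|\le L}|V_Q|\le\eta$, contrary to the choice of $L$.

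Let $\varrho(t)=\sup(\{|x|:|V(t,x)|\ge\eta\}\cup\{0\})$. This function is locally bounded, because $V\in C(\mathbb R;H^N)$. The claim says that $\varrho(t+T)\le\varrho(t)+L$ for large $t$. Thus $\limsup\varrho(t)/t\le L/T$ for every $T$, and $\varrho(t)=o(t)$. By (5.3) and Proposition 3.2, $|x_{j,\nu}|\le\varrho(t_\nu)+O(1)$. ∎

## 6. Integrated decay at regular time frequencies

Call $E\in\mathbb R$ *regular* if $1+R(E)V_Q$ is injective on $Y$ for every $Q\in\mathcal L$. We also regard the point $\infty$ of the one-point compactification of $\mathbb R$ as regular, and set $R(\infty)=0$.

**Lemma 6.1.** *Every $E>0$ is regular. If $E$ is regular, there are $C_E,T_E$ such that*
$$\|w\|_Y\le C_E\|w+R(E)W(t)w\|_Y\qquad(w\in Y,\ t\ge T_E).$$

*Proof.* Let $E>0$ and suppose $w=-R(E)V_Qw$ with $w\in Y$. The functions $w_\epsilon=-R(E+i\epsilon)V_Qw\in H^2$ converge to $w$ in $Y$, and
$$(H_0+V_Q-E-i\epsilon)w_\epsilon=V_Q(w_\epsilon-w)\to0\quad\text{in }Y'\subset L^{p_d'} .$$
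By (T3), $w=0$. So $E$ is regular.

The estimate is trivial for $E=\infty$. Suppose it fails for a finite regular $E$. Then there are $t_\nu\to\infty$ and $w_\nu$ with $\|w_\nu\|_Y=1$ and $w_\nu+R(E)h_\nu\to0$ in $Y$, where $h_\nu=W(t_\nu)w_\nu$.

Since $W(t)$ is bounded in $\ell^1L^\infty$, the sequence $h_\nu$ is bounded in $\ell^1L^2$. It is bounded below in $\ell^{8/7}L^2$, and hence, by interpolation, in $\ell^\infty L^2$. After lattice translations we may assume that $\|w_\nu\|_{L^2(C_0)}$ is bounded below.

Along a subsequence, $w_\nu\rightharpoonup w$ in $Y$, and $W(t_\nu)\to V_Q$ locally uniformly for some $Q\in\mathcal L$. Then $h_\nu\rightharpoonup V_Qw$ in $Y'$, so $w+R(E)V_Qw=0$. Since $(H_0-E)R(E)h_\nu=h_\nu$, the sequence $R(E)h_\nu$ is bounded in $H^2_{\rm loc}$. Thus $w_\nu\to w$ in $L^2_{\rm loc}$ and $w\ne0$. This contradicts regularity. ∎

### Local space-time norms

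For $F$ on $\mathbb R\times\mathbb R^d$, define the following *functions of $t$*:
$$[F]_{p,q}(t)=\big\|\,\|F\|_{L^q([t,t+1]\times C_y)}\big\|_{\ell^p_y},\qquad[F]=[F]_{8,2},\qquad[F]'=[F]_{8/7,2}.$$
They satisfy $[\phi(D)F]_{p,q}\le|\check\phi|*[F]_{p,q}$. Hölder's and Minkowski's inequalities give

$$
[Zv]'\le[Z]_{4/3,\infty}[v],\qquad[Zw]'\le[Z]_{2,\infty}[w]_{2,2}, \tag{6.1}
$$

$$
[v](t)\le\|v\|_{L^2([t,t+1];Y)},\qquad\|F\|_{L^2([t,t+1];Y')}\le[F]'(t). \tag{6.2}
$$

By (6.2), an operator kernel with $\|B(s)\|_{Y'\to Y}\le k(s)$ satisfies $[B*F]\le k*[F]'$.

If $P_1\in W^{1,1}(\mathbb R)$ and $\varsigma\in C_c^\infty(\mathbb R^d)$, then

$$
[P_1*_t(\varsigma*F)]_{p,\infty}\le\tilde P_1*[F]_{p,1},\qquad\|\tilde P_1\|_1\le C\|P_1\|_{W^{1,1}}, \tag{6.3}
$$

where $\tilde P_1(s)=C\sup_{|s'-s|\le1}|P_1(s')|$. In particular $[W]_{1,\infty}$ is bounded.

Lemma 6.1 transfers to these norms. If $h=v+R(E)Wv$, then $(1+R(E)W)(v-h)=-R(E)Wh$ at each time. By Lemma 6.1, (6.2) and (6.1), we get $[v-h]\le C[Wh]'\le C[h]$ for $t\ge T_E$. Enlarging $C_E$, we obtain, for regular $E$,

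$$
[v](t)\le C_E\,[v+R(E)Wv](t)\qquad(t\ge T_E). \tag{6.4}
$$

The next lemma says that $G$ is close to $R(E)$ on a narrow frequency window. For finite $E$, this is the localization step of Wiener's lemma; compare [BG].

**Lemma 6.2.** *Let $E\in\mathbb R\cup\{\infty\}$ and $\epsilon>0$. There are a multiplier $\psi$, equal to $1$ near $E$, and a function $k\ge0$ with $\|k\|_1\le\epsilon$, such that*
$$[(G-R(E))\psi(D)F]\le k*[F]'$$
*whenever $[F]'$ is bounded.*

*Proof.* For finite $E$, take $\psi=\beta((\cdot-E)/\delta)$. The operator has kernel
$$B(s)=i\int_0^\infty e^{-is'H_0}\big(\check\psi(s-s')-e^{iEs'}\check\psi(s)\big)\,ds' .$$
Since $\check\psi(s)=e^{-iEs}\delta\check\beta(\delta s)$,
$$\int\|B(s)\|_{Y'\to Y}\,ds\le C\int_0^\infty\langle s'\rangle^{-9/8}\min(1,\delta s')\,ds' .$$
This tends to zero as $\delta\to0$.

For $E=\infty$, take $\psi=1-\beta_\Lambda$ with $\Lambda\ge1$. Write $F=\int F_\tau\,d\tau$, where $F_\tau=1_{[\tau,\tau+1]}F$.

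The symbol of $G\psi(D)$ is $\psi(\omega)R(\omega)$. By (T2), its $Y'\to Y$ norm is at most $C\Lambda^{-1/(d+1)}$. Apply Plancherel's theorem in time on each cube, and Minkowski's inequality as in (6.2) in the variable $\omega$. This gives
$$[G\psi(D)F_\tau](t)\le C\Lambda^{-1/(d+1)}[F]'(\tau).$$

The kernel of $G\psi(D)$ is $O(\langle s\rangle^{-9/8})$, uniformly in $\Lambda$. So the same quantity is also at most $C\langle t-\tau\rangle^{-9/8}[F]'(\tau)$. We may therefore take
$$k(s)=C\min\big(\Lambda^{-1/(d+1)},\langle s\rangle^{-9/8}\big)$$
with $\Lambda$ large. ∎

**Proposition 6.3.** *Every regular $E$ has an open neighbourhood $O$ with the following property. Let $\phi$ be a multiplier supported in $O$, equal to $1$ near $\infty$ if $E=\infty$. Then $\phi(D)(Vu)$ and its spatial gradient belong to $L^2(\mathbb R;Y')$.*

*Proof.* Call such multipliers *admissible*. Let $(w,S)$ be either
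$$(u,\ V^0u)\qquad\text{or}\qquad(\partial_iu,\ V^0\partial_iu+(\partial_iV)u).$$
In both cases $[w]_{2,2}$ is bounded, and on the whole time axis
$$w=w^0-G(Ww+S),\qquad w^0=1_{t\ge0}e^{-itH_0}w(0).$$
Put $\mathcal C(Z,w)=\phi(D)(Zw)-Z\phi(D)w$, and
$$v=\phi(D)w,\qquad e=\mathcal C(W,w)+\phi(D)S,\qquad F=\phi(D)(Ww+S)=Wv+e .$$
By (6.1) and (6.2), it suffices to show that $[v]$ and $[e]'$ lie in $L^2(\mathbb R)$.

**Step 1: a convolution inequality.** Take $\psi$ from Lemma 6.2, and let $O$ be a neighbourhood of $E$ on which $\psi=1$. For admissible $\phi$ we have $\psi(D)F=F$ and
$$v+R(E)Wv=\phi(D)w^0-(G-R(E))F-R(E)e .$$
By (5.2), $[\phi(D)w^0]\in L^2\cap L^\infty$. Also $1_{t\le T_E}[v]\in L^2\cap L^\infty$, because $w$ vanishes for negative times.

Choose $\epsilon$ in Lemma 6.2 so that $\epsilon\,C_E\sup_t[W]_{4/3,\infty}\le\frac14$. This fixes $O$ independently of $\phi$. Then (6.4) gives, on all of $\mathbb R$,

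$$
[v]\le h+k*[v]+C\big([e]'+k*[e]'\big),\qquad h\in L^2\cap L^\infty,\quad\|k\|_1\le\tfrac14. \tag{6.5}
$$

The function $[v]$ is bounded. So if $[v]\le h_1+k_1*[v]$ with $h_1\in L^p$, $k_1\ge0$ and $\|k_1\|_1<1$, iteration gives $[v]\le\sum_{l\ge0}k_1^{*l}*h_1\in L^p$.

**Step 2: the commutator.** Given an admissible $\phi$, choose an admissible $\tilde\phi$ equal to $1$ on a neighbourhood of $\operatorname{supp}\phi$. For small $\delta$ and large $\Lambda$, split $W$ into
$$W_{\rm lo}=\beta_\delta(D)W,\qquad W_{\rm mid}=(\beta_\Lambda-\beta_\delta)(D)W,\qquad W_{\rm hi}=(1-\beta_\Lambda)(D)W .$$

*Middle frequencies.* Call a potential $Z$ *negligible* if $[Z]_{2,\infty}\in L^2\cap L^\infty$. For such $Z$, (6.1) shows that $[\mathcal C(Z,w)]'$ and $[\phi(D)(Zw)]'$ lie in $L^2\cap L^\infty$. By Lemma 3.1(1),(2) and Sobolev embedding on unit cubes, $V^0$ and $W_{\rm mid}$ are negligible.

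*Low frequencies.* Choose $2\delta<\operatorname{dist}(\operatorname{supp}\phi,\operatorname{supp}(1-\tilde\phi))$, and put $\tilde v=\tilde\phi(D)w$. Comparing frequency supports gives $\mathcal C(W_{\rm lo},w-\tilde v)=0$. Hence
$$\mathcal C(W_{\rm lo},w)(t)=\int\big(W_{\rm lo}(t-s)-W_{\rm lo}(t)\big)\tilde v(t-s)\,\check\phi(ds).$$

The function $[\partial_tW_{\rm lo}]_{1,\infty}$ is bounded. By (6.3) and Lemma 3.1(3), $[\partial_tW_{\rm lo}]_{2,\infty}\in L^n$. Interpolating in $y$ gives $[\partial_tW_{\rm lo}]_{4/3,\infty}\in L^{2n}$. Thus $[W_{\rm lo}(\cdot-s)-W_{\rm lo}]_{4/3,\infty}$ has $L^{2n}$ norm $O(|s|)$. By (6.1) and Hölder's inequality in time,

$$
[\tilde v]\in L^{2n/l}\quad\Longrightarrow\quad[\mathcal C(W_{\rm lo},w)]'\in L^{2n/(l+1)}\qquad(0\le l<n), \tag{6.6}
$$

where $L^{2n/0}$ means $L^\infty$.

*High frequencies.* Suppose here that $E=\infty$ and $w=u$. We have
$$W_{\rm hi}=-P_\Lambda*_t(\sigma*\sigma*|u|^2),\qquad P_\Lambda=(1-\beta_\Lambda)(D)P,$$
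and $P_\Lambda\to0$ in $W^{1,1}$ as $\Lambda\to\infty$.

The function $u-v$ has compact time-frequency support, and hence so does $|u-v|^2$. For large $\Lambda$ we may therefore replace $|u|^2$ in this formula by
$$|u|^2-|u-v|^2=\operatorname{Re}\big(v\,\overline{(2u-v)}\big).$$
The $[\cdot]_{2,1}$ norm of this product is at most $[v]\,[2u-v]_{2,2}\le C_\phi[v]$. By (6.3),

$$
[W_{\rm hi}]_{2,\infty}\le k_\Lambda*[v],\qquad\|k_\Lambda\|_1\to0\ \text{ as }\Lambda\to\infty. \tag{6.7}
$$

All these estimates remain valid with $\partial_iW,\partial_iV^0$ in place of $W,V^0$, since the derivative falls on $\sigma$.

**Step 3: the bootstrap.** We prove by induction on $l=0,\dots,n$ that $[\phi(D)w]\in L^{2n/l}$ for every admissible $\phi$. The case $l=0$ is clear. We treat three cases in order.

*(i) $E=\infty$ and $w=u$.* Assume the claim for some $l<n$, and apply it to $\tilde\phi$. Step 2 gives
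$$[e]'\le h_2+k'_\Lambda*[v],\qquad h_2\in L^{2n/(l+1)},\quad\|k'_\Lambda\|_1\to0\ \text{ as }\Lambda\to\infty.$$
Insert this into (6.5), take $\Lambda$ large, and iterate as in Step 1. This gives $[v]\in L^{2n/(l+1)}$, and then $[e]'\in L^{2n/(l+1)}$.

At the last step both functions lie in $L^2$. By (6.7), $W_{\rm hi}$ and $\nabla W_{\rm hi}$ are then negligible for some $\Lambda$, which we now fix.

*(ii) $E$ finite and $w=u$.* Now $V^0$, $W_{\rm mid}$ and $W_{\rm hi}$ are all negligible. The induction follows directly from (6.5) and (6.6).

*(iii) $w=\partial_iu$.* The only new term in $e$ is
$$\phi(D)((\partial_iV)u)=\phi(D)((\partial_iV^0)u)+(\partial_iW)\phi(D)u+\mathcal C(\partial_iW,u).$$
Its $[\cdot]'$ norm is bounded, and it lies in $L^2$ by Step 2 and the result for $w=u$. The induction then proceeds as in (ii). ∎

## 7. End of the proof of Theorem A

### The energy norm

Let $\mathcal G\subset\mathbb R\cup\{\infty\}$ be the union of the neighbourhoods given by Proposition 6.3. It is open and, by Lemma 6.1, contains $(0,\infty)\cup\{\infty\}$. Let $\chi$ be a multiplier supported in $\mathcal G$ and equal to $1$ near $\infty$, with $0\le\chi\le1$. We claim that

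$$
\|\chi(H_0)r_\nu\|_{H^1}\to0 . \tag{7.1}
$$

By a finite partition of unity and Proposition 6.3, $\chi(D)(Vu)$ and its gradient lie in $L^2_tY'$. Apply $\chi(D)$ to the formula $u=1_{t\ge0}e^{-itH_0}u(0)-G(Vu)$. By (5.2), $e^{itH_0}(\chi(D)u)(t)$ converges strongly in $H^1$. Its weak limit is
$$\int e^{isH_0}u_+\,\check\chi(ds)=\chi(H_0)u_+ .$$
Thus

$$
(\chi(D)u)(t)-e^{-itH_0}\chi(H_0)u_+\to0\quad\text{in }H^1. \tag{7.2}
$$

By Proposition 3.2, $(\chi(D)u)(t_\nu,\cdot+x_{j,\nu})\rightharpoonup\chi(E_j)Q_j$. Free Schrödinger waves tend to zero in $Y$, so (7.2) forces $\chi(E_j)=0$. Therefore (7.2) says that

$$
(\chi(D)r_\nu)(0)\to0\quad\text{in }H^1. \tag{7.3}
$$

Now let $\vartheta=1-\chi\in C_c^\infty$. By (5.5), $r_\nu(s)-e^{-isH_0}r_\nu(0)\to0$ in $L^2$ for each $s$, and this difference is uniformly bounded. Dominated convergence gives

$$
(\vartheta(D)r_\nu)(0)-\vartheta(H_0)r_\nu(0)\to0\quad\text{in }L^2. \tag{7.4}
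$$

Both terms in (7.4) are bounded in $H^2$. Indeed, $\vartheta(H_0)$ is smoothing, $Q_j\in H^2$, and
$$H_0\vartheta(D)u=D\vartheta(D)u-\vartheta(D)(Vu)-i\check\vartheta(t)u(0)$$
is bounded in $L^2$. So (7.4) holds in $H^1$. Adding it to (7.3) proves (7.1).

Given $\epsilon>0$, choose $\chi=1$ on $[\epsilon,\infty)$. Then
$$\limsup_\nu\|\nabla r_\nu\|_2\le\limsup_\nu\|\nabla\vartheta(H_0)r_\nu\|_2\le\sqrt{2\epsilon}\,\sup_\nu\|r_\nu\|_2 .$$
Letting $\epsilon\to0$ proves (1.3).

The gradients of the terms in (1.3) are asymptotically orthogonal. Together with (1.2), (5.4) and Proposition 3.3, this gives Theorem A(2).

### The $L^2$ norm without zero-energy solutions

Suppose $w\in Y$ solves $w+R(0)V_Qw=0$. Then $(H_0+V_Q)w=0$, and $w$ vanishes at infinity by interior elliptic estimates. So outside the exceptional case of Theorem A(3), the energy $0$ is regular. We can then take $\chi=1$ on $[0,\infty)$, and (7.1) reads $\|r_\nu\|_{H^1}\to0$.

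### The $L^2$ norm for $d\ge5$

We use the double Duhamel argument, as in [T2]. Since $e^{isH_0}r_\nu(s)\rightharpoonup0$ as $s\to\infty$, we have the two representations
$$r_\nu=i\int_0^\infty e^{is'H_0}F_\nu(s')\,ds'=e^{-it_\nu H_0}r_\nu(-t_\nu)-i\int_{-t_\nu}^0e^{isH_0}F_\nu(s)\,ds,$$
where the first integral converges weakly. Pairing them and using the $L^1\to L^\infty$ dispersive estimate gives

$$
\|r_\nu\|_2^2\le\big|\langle r_\nu,e^{-it_\nu H_0}r_\nu(-t_\nu)\rangle\big|+C\int_{-t_\nu}^0\int_0^\infty\frac{\|F_\nu(s)\|_{L^1\cap L^2}\|F_\nu(s')\|_{L^1\cap L^2}}{\langle s'-s\rangle^{d/2}}\,ds'ds .
$$

Because $d/2>2$, the double integral tends to zero by (5.5) and dominated convergence.

For $h\in L^1\cap L^2$, the first representation gives
$$|\langle r_\nu,e^{-it_\nu H_0}h\rangle|\le Ct_\nu^{1-d/2}\|h\|_1 .$$
Now $r_\nu(-t_\nu)=u(0)-u_+-\sum_je^{it_\nu E_j}Q_{j,\nu}$ is a finite sum of translates and phase rotations of fixed $L^2$ functions. Approximating these functions in $L^2$ by elements of $L^1\cap L^2$ shows that the first term also tends to zero.

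Hence $\|r_\nu\|_2\to0$, and Theorem A is proved. ∎
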